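\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Definition}[Lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\cJ}{\mathcal J}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Lip}{\mathrm{Lip}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Joint Quasimodes and a Rate for QUE]{Joint Quasimodes, Large Entropy, and a Rate for Quantum Unique Ergodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brooks and Lindenstrauss proved that joint $o(1)$-quasimodes of the Laplacian and one Hecke operator on a compact congruence surface equidistribute. We bound the error by a fixed power of $\omega+1/\log r$, where $\omega$ is the order of the quasimode and $r$ is its spectral parameter. A power of $\omega$ is the best one can have. In particular, every Hecke--Maass form on these surfaces satisfies Quantum Unique Ergodicity with error $O((\log r)^{-c})$, unconditionally.

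The proof uses the multislicing theorem of B\'enard and He in place of measure classification.
\end{abstract}

\maketitle

\section{Introduction}

According to the Quantum Unique Ergodicity (QUE) Conjecture of Rudnick and Sarnak \cite{RS}, the mass of a Laplace eigenfunction on a compact negatively curved manifold should spread out evenly as the eigenvalue grows. Lindenstrauss \cite{Lin} proved this for Hecke eigenfunctions on compact congruence surfaces, using entropy bounds obtained with Bourgain \cite{BoL}. Brooks and Lindenstrauss \cite{BL} later showed that one Hecke operator is enough, and that both eigenvalue equations need hold only approximately. These proofs pass to a limit measure and identify it by a classification theorem, so they do not say how fast the mass spreads. Here we obtain a rate, under the hypotheses of \cite{BL}.

We work in the setting of that paper. Let $R$ be a maximal order in an indefinite quaternion division algebra $H$ over $\Q$, and identify $H\otimes\R$ with $\operatorname{Mat}_2(\R)$. An element $\alpha$ of positive norm has an image $\underline\alpha$ in $G=\PSL_2(\R)$. The elements of $R$ of norm one give a cocompact lattice $\Gamma$. Put $M=\Gamma\backslash\mathbb H$ and $X=\Gamma\backslash G$, both normalized to have volume one. The geodesic flow on $X$ is right multiplication by $a_t=\operatorname{diag}(e^{t/2},e^{-t/2})$. Fix a prime $p$ at which $H$ is unramified. With $R(m)$ denoting the elements of norm $m$, the Hecke operator is
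\[
T_pf(x)=p^{-1/2}\sum_{\alpha\in R(1)\backslash R(p)}f(\underline\alpha x).
\]

Let $r\ge2$ and $0\le\omega\le\frac12$. A unit vector $\phi\in L^2(M)$ is a \textbf{joint $\omega$-quasimode with parameter $r$} if, for some $\lambda\in\R$,
\[
\|(\Delta+\tfrac14+r^2)\phi\|_2\le r\omega
\qquad\text{and}\qquad
\|(T_p-\lambda)\phi\|_2\le\omega .
\]
Its \textbf{microlocal lift} is a probability measure $\mu_\phi$ on $X$, defined in Section~\ref{lifts}. The main theorem of \cite{BL} says that if $r\to\infty$ and $\omega\to0$, then almost every ergodic component of any limit of the $\mu_\phi$ has positive entropy. With \cite{Lin}, this gives $\mu_\phi\to\vol$. Our main result is the following, where $\|f\|_{\Lip}$ is the sum of the supremum norm and the Lipschitz constant.

\begin{Theorem}\label{main}
There are $C,c>0$, depending only on $\Gamma$ and $p$, such that for every joint $\omega$-quasimode $\phi$ with parameter $r$ and every Lipschitz function $f$ on $X$,
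\[
\Bigl|\int_X f\,d\mu_\phi-\int_X f\,d\vol\Bigr|\le C\Bigl(\omega+\frac1{\log r}\Bigr)^{c}\|f\|_{\Lip}.
\]
For functions $f$ on $M$, the same holds with $|\phi|^2d\vol$ in place of $\mu_\phi$.
\end{Theorem}

\begin{Corollary}\label{eigen}
Let $\phi$ be a unit eigenfunction of $\Delta$ on $M$ with parameter $r\ge2$, and suppose that $\phi$ is a sum of $d$ eigenfunctions of $T_p$. Then
\[
\Bigl|\int_X f\,d\mu_\phi-\int_X f\,d\vol\Bigr|\le C\,d\,(\log r)^{-c}\|f\|_{\Lip}.
\]
\end{Corollary}

The case $d=1$ covers all Hecke--Maass forms on $M$. It implies, for instance, that they equidistribute in balls of radius $(\log r)^{-c/4}$. The general case shows that QUE holds for every eigenbasis on $M$ if the multiplicities of $\Delta$ are $o((\log r)^c)$.

Both statements come from a result in which the Laplacian does not appear. Write $A_\tau f(y)=\frac1\tau\int_0^\tau f(ya_t)\,dt$.

\begin{Theorem}\label{hecke}
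There are $C,c>0$, depending only on $\Gamma$ and $p$, with the following property. If $\Phi\in L^2(X)$ is a unit vector, $\lambda\in\R$, and $\|(T_p-\lambda)\Phi\|_2\le\omega$, then for all $\tau>0$ and all Lipschitz $f$,
\[
\int_X\Bigl|A_\tau f-\int f\,d\vol\Bigr|\,|\Phi|^2\,d\vol\le C\Bigl(\omega+\frac1\tau\Bigr)^c\|f\|_{\Lip}.
\]
\end{Theorem}

To our knowledge, no unconditional rate valid for all Hecke--Maass forms was previously available, even with the full Hecke algebra. The later extensions of \cite{Lin,BL}, such as \cite{Sh,SS}, still depend on measure classification. Watson's formula \cite{Wa} gives a power of $r$ if one assumes subconvexity for certain triple product $L$-functions; see also \cite{BHMWW}. Unconditional rates are known on average over the spectrum \cite{Ze,LS}, for Eisenstein series \cite{LS}, and for dihedral forms \cite{Sa,LY}. For holomorphic forms on the modular surface, Holowinsky and Soundararajan \cite{HS} save a power of the logarithm, using the Fourier expansion at the cusp and Deligne's bound.

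Apart from the value of $c$, the dependence on $\omega$ in Theorem~\ref{main} is sharp. Brooks \cite{Br} constructed $O(1/\log r)$-quasimodes $\phi$ of $\Delta$ that concentrate positive mass on a closed geodesic. Cut the range of the spectrum of $T_p$ into $n$ equal intervals. Let $f$ be a bump function around the geodesic in $M$, whose width is a small multiple of $n^{-2}$. By the triangle inequality, one of the $n$ spectral components $\phi'$ of $\phi$ has $\int f|\phi'|^2\gtrsim n^{-2}$. For large $r$, normalizing $\phi'$ gives a joint $O(1/n)$-quasimode with error $\gtrsim n^{-4}\|f\|_{\Lip}$. Hence $c\le4$.

We prove Theorem~\ref{hecke} by showing that $|\Phi|^2d\vol$ has nearly maximal local entropy along most orbit segments (Proposition~\ref{entropy}). There are three steps. First, a Riesz product of the wave kernels of \cite{BL} shows that, at most scales, a typical point has exponentially many Hecke neighbours of comparable mass. Second, a large separated set equidistributes when all its points are moved by the same random horocycle displacement and then by the flow. This step follows the scheme of B\'enard--He \cite{BH} and B\'enard--He--Zhang \cite{BHZ}, which builds on \cite{Bo,BFLM}; we adapt it to dependent increments. Third, we exploit the fact, also basic to \cite{Lin}, that Hecke neighbours undergo the same displacements. If many neighbours lose a little entropy on the same time intervals, then the common displacement must lose almost all its entropy on a set of times of about the same total length. Iterating this over scales gives the power saving. An earlier quantitative substitute for measure rigidity, on the circle, is in \cite{BLMV}.

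Our exponent is very small, and for eigenfunctions the bound is far from the expected $r^{-1/2+o(1)}$. Compactness is used throughout, and we make no claim about surfaces with cusps.

\subsection*{Conventions}
We give $G$ the left-invariant metric in which the standard $\mathfrak{sl}_2$-triple is orthonormal, and $X$ the quotient metric. Test functions are real. Implied constants, and constants called $C$ or $c$, depend only on $\Gamma$ and $p$, and in Section~\ref{equi} also on $\delta$.

\section{Quantitative Microlocal Lifts}\label{lifts}

This section recalls Wolpert's lift \cite{Wo}, in the form used in \cite{BL}, and keeps track of the error terms.

\subsection{Defining the Lift}
Let $\Pi$ be the projection onto the eigenfunctions with parameter in $[r-1,r+1]$. On its kernel $|\Delta+\frac14+r^2|\ge r$, so $\|\phi-\Pi\phi\|_2\le\omega$. The normalization of $\Pi\phi$ therefore lies within $2\omega$ of $\phi$, and satisfies both quasimode inequalities with $2\omega$. We define the lift of $\phi$ to be the lift of this vector, and assume from now on that $\phi=\Pi\phi$.

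Consider the left-invariant vector fields
\[
Y_0=\tfrac12\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
Y_1=\tfrac12\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
Y_2=\tfrac12\begin{pmatrix}0&1\\-1&0\end{pmatrix},
\]
and put $E^\pm=Y_0\pm iY_1$. The Casimir operator $\mathcal C=Y_0^2+Y_1^2-Y_2^2$ restricts to $\Delta$ on $L^2(M)$. For an eigenfunction $\phi_0$ with real parameter $t$, the relations $E^\pm\phi_n=(it+\frac12\pm n)\phi_{n\pm1}$ define vectors $\phi_n$ of the same norm, with $Y_2\phi_n=in\phi_n$. Extend the maps $\phi_0\mapsto\phi_n$ linearly to the range of $\Pi$. They are isometries with orthogonal ranges, they commute with $T_p$ and $\mathcal C$, and
\begin{equation}\label{ladder}
\|E^\pm\phi_n-(ir+\tfrac12\pm n)\phi_{n\pm1}\|_2\le1 .
\end{equation}
Set
\[
\Phi=(2\lfloor\sqrt r\rfloor+1)^{-1/2}\sum_{|n|\le\sqrt r}\phi_n,\qquad \mu_\phi=|\Phi|^2d\vol .
\]
Then $\|(T_p-\lambda)\Phi\|_2\lesssim\omega$ and $\|(\mathcal C+\frac14+r^2)\Phi\|_2\lesssim r\omega$.

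\subsection{Approximate Invariance}

\begin{Lemma}\label{egorov}
For $f\in C^2(X)$ and $\tau>0$,
\[
|\mu_\phi(A_\tau f)-\mu_\phi(f)|\lesssim\omega\tau\|f\|_\infty+r^{-1/4}e^{2\tau}\|f\|_{C^2}.
\]
If $f$ is a function on $M$, then $\mu_\phi(f)=\int f|\phi|^2d\vol+O(r^{-1/2}\|f\|_{C^1})$.
\end{Lemma}

\begin{proof}
Summing \eqref{ladder} gives $\|(E^\pm-ir)\Phi\|_2\lesssim r^{3/4}$, the largest contribution coming from the two ends of the sum. Thus $(Y_0-ir)\Phi$, $Y_1\Phi$ and $Y_2\Phi$ all have norm $O(r^{3/4})$. By the Leibniz rule,
\[
\langle\mathcal C(f\Phi)-f\mathcal C\Phi,\Phi\rangle=2ir\,\mu_\phi(Y_0f)+O(r^{3/4}\|f\|_{C^2}).
\]
Since $\mathcal C$ is symmetric, the left side is $O(r\omega\|f\|_\infty)$. Apply this to $f(\cdot\,a_t)$, whose $C^2$ norm is $O(e^{2t}\|f\|_{C^2})$, and integrate in $t$. This proves the first claim.

For the second, expand $\int E^+(f\phi_n\overline{\phi_{n+1}})\,d\vol=0$ and use \eqref{ladder}. The result is
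\[
(ir+\tfrac12+n)\bigl(\langle f\phi_{n+1},\phi_{n+1}\rangle-\langle f\phi_n,\phi_n\rangle\bigr)=O(\|f\|_{C^1}).
\]
Summing at most $\sqrt r$ of these differences gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{eigen}, given Theorem~\ref{hecke}]
Let $\|f\|_{\Lip}\le1$. After smoothing, at a cost of $O(1/\log r)$, we may assume that $\|f\|_{C^2}\lesssim\log r$. Take $\tau=(\omega+1/\log r)^{-1/2}\le\sqrt{\log r}$. Lemma~\ref{egorov} gives $\mu_\phi(f)=\mu_\phi(A_\tau f)+O(1/\tau)$, and Theorem~\ref{hecke} estimates $\mu_\phi(A_\tau f)$. The statement on $M$ follows from the second part of the lemma.

In the corollary, Lemma~\ref{egorov} applies with $\omega=0$, because its proof does not involve $T_p$. Write $\Phi$ as a sum of at most $d$ orthogonal eigenfunctions $\Phi_i$ of $T_p$. Then $|\Phi|^2\le d\sum|\Phi_i|^2$, and we apply Theorem~\ref{hecke} to each $\Phi_i/\|\Phi_i\|_2$.
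\end{proof}

\section{The Growth Lemma}\label{growth}

The Hecke correspondence at $p$ partitions $X$ into $(p+1)$-regular trees, and $\sqrt p\,T_p$ is the adjacency operator. Let $\cB_N(y)$ be the ball of radius $N$ about $y$ in its tree. It has at most $3p^N$ points, and $\cB_N(yg)=\cB_N(y)g$ for $g\in G$. The correspondence is symmetric and preserves volume, so for $F\ge0$,
\begin{equation}\label{transport}
\int_X\sum_{x\in\cB_N(y)}F(x,y)\,dy=\int_X\sum_{x\in\cB_N(y)}F(y,x)\,dy .
\end{equation}

Let $B_0\ge40\log_2p$ be a power of two, and set
\[
Q=2^{27},\qquad \kappa=\frac{\log_2p}{256\,QB_0}.
\]
Let $K\ge8Q$ be a power of two. It will be fixed in Section~\ref{proof}, in terms of $\Gamma$ and $p$. Let $h$ be a sufficiently large integer, and put
\[
T=K^{3h},\qquad \ell_j=K^j,\qquad N_j=\ell_j/B_0,\qquad n_j=N_j/(8Q)
\]
for $2h\le j\le3h$. We call $j$ a \textbf{level}. Note that $T^{2/3}\le\ell_j\le T$, that $n_j$ is even, and that
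\begin{equation}\label{sizes}
p^{n_j/8}=2^{4\kappa\ell_j},\qquad p^{4N_j}\le2^{\ell_j/10}.
\end{equation}

Here and in Section~\ref{proof}, until the final paragraph, $\Phi$ is a Borel function of norm one in $L^2(X)$ such that
\begin{equation}\label{window}
\text{the $T_p$-spectrum of $\Phi$ lies in }[\lambda-T^{-3},\lambda+T^{-3}].
\end{equation}
We write $\mu=|\Phi|^2d\vol$.

\begin{Definition}
Two points are \textbf{comparable} if $\Phi$ is nonzero at both and $\lfloor\log_2|\Phi|\rfloor$ takes the same value at both. A level $j\in(2h,3h]$ is \textbf{good} for $y$ if $\cB_{N_j}(y)$ contains at least $2^{4\kappa\ell_j}$ points comparable to $y$. Otherwise it is \textbf{bad}.
\end{Definition}

\subsection{A Product of Wave Kernels}

\begin{Lemma}\label{riesz}
The set of points with more than $h/10$ bad levels has $\mu$-measure at most $2^{1-h}$.
\end{Lemma}

\begin{proof}
Define polynomials $C_n$ by $C_n(2\cos\vartheta)=\cos n\vartheta$. We use the Propagation Lemma of \cite[\S3]{BL}: for even $n>0$, the kernel of $C_n(T_p)$ on the tree equals $\frac12p^{-n/2}$ at distance $n$, equals $\frac{1-p}2p^{-n/2}$ at smaller even distances, and vanishes elsewhere.

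For each level put $P_j=\sum_{i=1}^Q\pm C_{in_j}$, with signs chosen to make every term nonnegative at $\lambda$. Since $C_{2n}=2C_n^2-1$, we have $|C_n|+|C_{2n}|\ge\frac12$ on $\R$. Pairing $i$ with $2i$ for $Q/4<i\le Q/2$ gives $P_j(\lambda)\ge Q/8$. It follows that $P_j\ge Q/16$ on the whole window \eqref{window}. Indeed, if the window meets $[-2,2]$, then $|C_n'|\lesssim T^2$ on it for $n\le T$. If it does not, then every term of $P_j$ is at least $1$ on it.

Fix a nonempty set $\cJ\subset(2h,3h]$ of levels. Let $F$ be the set of points for which all levels in $\cJ$ are bad, and let $P=\prod_{j\in\cJ}P_j$. Then $\Phi=P(T_p)\Phi'$ with $\|\Phi'\|_2\le(16/Q)^{|\cJ|}$. Therefore
\begin{equation}\label{dual}
\mu(F)=\langle1_F\Phi,\Phi\rangle\le(16/Q)^{|\cJ|}\,\|P(T_p)1_F\Phi\|_2 .
\end{equation}

The frequencies of $P(2\cos\vartheta)^2$ have the form $\sum_{j\in\cJ}m_jn_j$ with $|m_j|\le2Q$. If $j$ is the largest index with $m_j\ne0$, then this sum has absolute value in $[n_j/2,N_j/2]$, because $K\ge8Q$. Hence
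\[
P^2=(Q/2)^{|\cJ|}+\sum_nb_nC_n,\qquad\sum_n|b_n|\le Q^{2h}\le T,
\]
where each $n$ is even and lies in $[n_j/2,N_j/2]$ for some $j\in\cJ$.

For such $n$ and $j$, a ball of radius $n$ contains fewer than $p^{n_j/8}$ mutually comparable points of $F$. Use \eqref{transport} and sum over dyadic ranges of $|\Phi(x)|$:
\begin{align*}
|\langle C_n(T_p)1_F\Phi,1_F\Phi\rangle|
&\le2p^{1-n/2}\int_F|\Phi(y)|\sum_{\substack{x\in F\cap\cB_n(y)\\|\Phi(x)|\le|\Phi(y)|}}|\Phi(x)|\,dy\\
&\le8p^{1-n/2+n_j/8}\mu(F)\le8p^{1-n_j/8}\mu(F).
\end{align*}
For large $h$ this gives $\|P(T_p)1_F\Phi\|_2^2\le2(Q/2)^{|\cJ|}\mu(F)$. Now \eqref{dual} yields $\mu(F)\le2(128/Q)^{|\cJ|}=2^{1-20|\cJ|}$. Sum over the at most $2^h$ sets $\cJ$ with $|\cJ|>h/10$.
\end{proof}

\subsection{Sparse Sets}
Call a Borel set $F$ \textbf{$j$-sparse} if $\#(F\cap\cB_{2N_j}(y))\le2^{2\kappa\ell_j}$ for all $y\in F$. The next lemma takes the place of Hecke recurrence.

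\begin{Lemma}\label{sparse}
If $F$ is $j$-sparse, then $\mu\{y\in F: j\text{ is good for }y\}\le4\cdot2^{-2\kappa\ell_j}$.
\end{Lemma}

\begin{proof}
If $j$ is good for $y$, then $2^{4\kappa\ell_j}|\Phi(y)|^2\le4\sum_{x\in\cB_{N_j}(y)}|\Phi(x)|^2$. Integrate over these $y\in F$ and apply \eqref{transport}. Every ball of radius $N_j$ contains at most $2^{2\kappa\ell_j}$ points of $F$, and the bound follows.
\end{proof}

We also need a version of the Diophantine estimates of \cite{BoL} and \cite[\S4]{BL}.

\begin{Lemma}\label{dioph}
There is $c>0$ such that for all $y\in X$ and $N\ge1$:
\begin{enumerate}
\item every other point of $\cB_N(y)$ is at distance at least $cp^{-N/2}$ from $y$;
\item at most $O(N^2)$ points of $\cB_N(y)$ have the form $yg$ with $g$ within $cp^{-N}$ of $\{a_t:|t|\le2\}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $y=\Gamma g_0$ with $g_0$ in a fixed compact set. If $yg\in\cB_N(y)$, then $\alpha=\pm p^{i/2}g_0gg_0^{-1}$ lies in $R(p^i)$ for some $i\le N$. Recall that $R$ is a lattice in $\operatorname{Mat}_2(\R)$.

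If $g\neq e$ is close to $e$, then $\alpha-\bar\alpha$ is a nonzero element of $R$ of size $O(p^{N/2}d(g,e))$. This proves (1).

In (2), any two of the resulting elements satisfy $\|\alpha\alpha'-\alpha'\alpha\|\lesssim c$, so they commute if $c$ is small. They are therefore integers of a single quadratic field, and they generate at most $\sum_{i\le N}(i+1)$ different ideals. Two that generate the same ideal differ by a unit of norm one. This unit has bounded image in $G$, so its trace is a bounded integer. A field has at most two elements of given trace and norm, so there are $O(1)$ such units.
\end{proof}

\section{Equidistribution along Diffuse Words}\label{equi}

Put
\[
u_s=\begin{pmatrix}1&0\\s&1\end{pmatrix},\qquad v_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad a^t=a_{t\log2}.
\]
Then $a^{-t}u_sa^t=u_{2^ts}$ and $a^{-t}v_sa^t=v_{2^{-t}s}$. For a finite or infinite binary word $w$, let $w|n$ denote its first $n$ digits, and put $s(w)=\frac1{100}\sum_iw_i2^{-i}$. If $w$ has length $n$, put $g_w=u_{s(w)}a^n$. We have $g_{ww'}=g_wg_{w'}$, and right multiplication by $g_w$ is $O(2^n)$-bi-Lipschitz on $X$.

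We use two standard consequences of the spectral gap (see \cite[\S2.4]{KM}; the Lipschitz versions follow by smoothing). There is $c_0>0$ such that, if $\int f\,d\vol=0$ and $\|f\|_{\Lip}\le1$, then for all $s\in\R$, $t\ge0$ and $x\in X$,
\begin{gather}
\Bigl|\int_Xf(yu_s)f(y)\,dy\Bigr|\lesssim(1+|s|)^{-c_0},\label{mixing}\\
\Bigl|\int_0^{1/100}f(xu_sa^t)\,ds\Bigr|\lesssim2^{-c_0t}.\label{horo}
\end{gather}

A random word $w$ of length $L$ is \textbf{$(\delta,k)$-diffuse} if the following holds whenever $n+m\le L$: given $w|n$, the word $w'$ formed by the next $m$ digits takes each value with probability at most $2^{2k-\delta m}$. In that case every interval $I$ of length at least $2^{-m}$ satisfies
\begin{equation}\label{frostman}
\mathbb P\bigl(s(w')\in I\bigm|w|n\bigr)\lesssim2^{2k}|I|^\delta .
\end{equation}

\begin{Proposition}\label{walk}
For each $\delta\in(0,1)$ there are $\eta>0$, $k_0$ and $K_0$ with the following property. Let $k\ge k_0$, and let $w$ be a $(\delta,k)$-diffuse word of length $L\ge K_0k$. Let $S\subset X$ be a $2^{-L/10}$-separated set with $|S|\ge2^{\delta L}$. Then for all Lipschitz $F$,
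\[
\Bigl|\E\,\frac1{|S|}\sum_{y\in S}F(yg_w)-\int F\,d\vol\Bigr|\le2^{-\eta L}\|F\|_{\Lip}.
\]
\end{Proposition}

The proof has the same three phases as those in \cite{BH,BHZ}. Because our digits are dependent, we follow the random sets $S_n=Sg_{w|n}$ themselves, rather than the law of a single point.

Let $e_n(\alpha,\rho)$ be the least proportion of $S_n$ that must be deleted so that no ball of radius $\rho$ contains more than $\rho^{3\alpha}|S|$ of the remaining points. Call $\alpha$ \textbf{attainable} if there is $b\in(0,\frac12)$, depending only on $\alpha$, $\delta$ and $\Gamma$, such that for all $k\ge1/b$ and all $w$ and $S$ as above,
\begin{equation}\label{attain}
\E\,e_n(\alpha,2^{-m})\le2^{-bm}\qquad\text{if }\ k/b\le m\le bL,\quad(1-b)L\le n\le L .
\end{equation}
Any number below an attainable one is attainable. Put $\beta=\min(\delta/120,c_0/24)$.

\subsection{Positive Dimension}

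\begin{Lemma}\label{initial}
The number $\beta$ is attainable.
\end{Lemma}

\begin{proof}
Let $\vartheta=\delta/10$ and $m_0=\lceil20k/\delta\rceil$. Condition on $w|n$, and let $w'$ consist of the next $m_0$ digits. For $0\ne Y\in\mathfrak{sl}_2(\R)$ put $Y'=\Ad(g_{w'}^{-1})Y$. The lower left entry of $Y'$ is
\[
2^{m_0}(Y_{21}-2sY_{11}-s^2Y_{12}),\qquad s=s(w').
\]
So $\|Y'\|\gtrsim2^{m_0/2}\|Y\|$, unless $s$ lies in one of two intervals of length $O(2^{-m_0/4})$. In all cases $\|Y'\|\gtrsim2^{-m_0}\|Y\|$. By \eqref{frostman},
\[
\E\|Y'\|^{-\vartheta}\lesssim\bigl(2^{-\vartheta m_0/2}+2^{\vartheta m_0+2k-\delta m_0/4}\bigr)\|Y\|^{-\vartheta}\lesssim2^{-\vartheta m_0/2}\|Y\|^{-\vartheta}.
\]

Fix two distinct points of $S$, and let $d_n$ be the distance between their images in $S_n$. If $d_n$ is less than a small multiple of $2^{-m_0}$, then the images differ by some $\exp Y$ with $d_n\asymp\|Y\|$ and $d_{n+m_0}\asymp\|Y'\|$. Otherwise $d_{n+m_0}\gtrsim2^{-2m_0}$. For large $k$ we conclude that
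\[
\E\,d_{n+m_0}^{-\vartheta}\le2^{-\vartheta m_0/3}\,\E\,d_n^{-\vartheta}+O(2^{2\vartheta m_0}).
\]
Iterate this from $d_0\ge2^{-L/10}$, using the bi-Lipschitz bound for a final incomplete step. For $n\ge L/2$ we get $\E\,d_n^{-\vartheta}\lesssim2^{3\vartheta m_0}\lesssim2^{6k}$.

Let $\rho=2^{-m}$, with $m$ as in \eqref{attain} and $b$ small. The expected proportion of pairs in $S_n\times S_n$ at distance at most $2\rho$ is at most $2^{-\delta L}+O(2^{6k}\rho^\vartheta)\le\rho^{\vartheta/2}$. Delete every point that has more than $\rho^{\vartheta/4}|S|$ points within $2\rho$ of it. The expected proportion deleted is at most $\rho^{\vartheta/4}$. So $\vartheta/12=\delta/120$ is attainable.
\end{proof}

\subsection{Increasing the Dimension}
Define a chart near the identity by $\psi(x_1,x_2,x_3)=u_{x_1}a_{2x_2}v_{x_3}$. The following is the multislicing theorem \cite[Theorem 1.6]{BH}, transported by $g\mapsto g^{-1}$ to suit right actions.

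\begin{Theorem}[B\'enard--He]\label{slicing}
For each $\beta>0$ there is $\epsilon>0$ such that the following holds for all sufficiently small $\rho_0>0$. Let $\alpha\in[\beta,1-\beta]$. Let $\sigma$ be a probability measure on $\SO(2)$, and $\nu$ a measure on the unit ball of $\SL_2(\R)$. Suppose that for all $\rho\in[\rho_0,\rho_0^\epsilon]$, balls of radius $\rho$ have $\sigma$-measure at most $\rho^\beta$ and $\nu$-measure at most $\rho^{3\alpha}$.

Then for each $\theta$ outside a set of $\sigma$-measure at most $\rho_0^\epsilon$, there is a set $A_\theta$, whose complement has $\nu$-measure at most $\rho_0^\epsilon$, such that
\[
\nu\bigl(A_\theta\cap\psi(\mathcal R)\theta\bigr)\le\rho_0^{3(\alpha+\epsilon)/2}
\]
for every axis-parallel $\rho_0\times\rho_0^{1/2}\times1$ box $\mathcal R\subset[-\frac12,\frac12]^3$.
\end{Theorem}

\begin{Lemma}\label{increment}
The number $1-\beta$ is attainable.
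\end{Lemma}

\begin{proof}
Take $\epsilon$ from Theorem~\ref{slicing}. Suppose that $\alpha\in[\beta,1-\beta]$ is attainable, with constant $b$. By Lemma~\ref{initial}, it is enough to show that $\alpha+\epsilon/2$ is attainable. Let $b'$ be sufficiently small in terms of $b$, $\epsilon$ and $\delta$, and let $k,m,n$ be as in \eqref{attain} with $b'$ in place of $b$. Put $\rho_0=2^{-2m}$.

Delete from $S_{n-m}$ the points accounting for $e_{n-m}(\alpha,2^{-m'})$, for every integer $m'\in[\epsilon m,2m]$. The expected proportion lost is at most $2m2^{-b\epsilon m}$. Condition on $w|(n-m)$, and give each remaining point mass $1/|S|$. Balls of radius $\rho\in[\rho_0,\rho_0^\epsilon]$ then have mass $O(\rho^{3\alpha})$. Cut this measure into $O(1)$ pieces, each supported in a ball $x_0B(e,\rho_1)$, where $\rho_1$ is a small constant. Lift each piece to $B(e,\rho_1)$. After division by a constant, it satisfies the hypothesis on $\nu$.

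Let $w'$ be the next $m$ digits. Write $u_{s(w')}=\theta^{-1}b_1$, where $b_1$ is upper triangular and $\theta$ is a rotation through an angle of size $\arctan s(w')$. Then $g_{w'}=\theta^{-1}a^mb_2$, where $b_2=a^{-m}b_1a^m$ is bounded. Let $\sigma$ be the conditional law of $\theta$. By \eqref{frostman}, it gives mass $O(2^{2k}\rho^{\delta/2})$ to balls of radius $\rho\ge\rho_0$. This is at most $\rho^\beta$ when $\rho\le\rho_0^\epsilon$, since $m\ge k/b'$. So Theorem~\ref{slicing} applies.

Suppose that $g,g'\in B(e,\rho_1)$, and that $x_0gg_{w'}$ and $x_0g'g_{w'}$ are within $\rho_12^{-m}$ of each other. Since $\rho_1$ is small compared with the injectivity radius,
\[
g'\theta^{-1}=g\theta^{-1}u_{\xi_1}a_{\xi_2}v_{\xi_3},\qquad
|\xi_1|\lesssim2^{-2m},\quad|\xi_2|\lesssim2^{-m},\quad|\xi_3|\lesssim\rho_1 .
\]
The $\psi$-coordinates of $g\theta^{-1}$ and $g'\theta^{-1}$ lie in $[-\frac14,\frac14]^3$. Right multiplication by $u_{\xi_1}$ changes each coordinate by $O(\xi_1)$. Right multiplication by $a_{\xi_2}v_{\xi_3}$ fixes the first coordinate and changes the second by $\xi_2/2$. Consequently, the $g\in B(e,\rho_1)$ for which $x_0gg_{w'}$ lies in a given ball of radius $2^{-m}$ are covered by $O(1)$ sets $\psi(\mathcal R)\theta$.

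Thus, outside an event of probability $O(\rho_0^\epsilon)$, we can delete a further proportion $O(\rho_0^\epsilon)$ and leave $O(2^{-3(\alpha+\epsilon)m}|S|)$ points of $S_n$ in each ball of radius $2^{-m}$. As $m\ge b'^{-2}$ is large,
\[
\E\,e_n(\alpha+\epsilon/2,2^{-m})\le2m2^{-b\epsilon m}+O(2^{-2\epsilon m})\le2^{-b'm}.\qedhere
\]
\end{proof}

\subsection{Using the Spectral Gap}

\begin{proof}[Proof of Proposition~\ref{walk}]
Assume that $\int F\,d\vol=0$ and $\|F\|_{\Lip}\le1$. Take $b$ from Lemma~\ref{increment}, and put $m=\lfloor bL/2\rfloor$. If $K_0$ is large, then $m\ge\max(k/b,8k/\delta)$. Condition on $w|(L-m)$. Let $w'$ be the last $m$ digits, and put $\tilde F(y)=\E F(yg_{w'})$. Then $\|\tilde F\|_{\Lip}\lesssim2^m$.

If $w''$ is an independent copy of $w'$, then $g_{w'}^{-1}g_{w''}=u_{2^m(s(w'')-s(w'))}$. Use \eqref{frostman} when $|s(w'')-s(w')|\le2^{-m/2}$, and \eqref{mixing} otherwise. This gives
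\[
\|\tilde F\|_2^2\lesssim2^{2k-\delta m/2}+2^{-c_0m/2}\lesssim2^{-12\beta m}.
\]

Let $\rho=2^{-2m}$, and delete from $S_{L-m}$ the points accounting for $e_{L-m}(1-\beta,\rho)$. Spread the mass $1/|S|$ of each remaining point uniformly over the $\rho$-ball around it. The resulting density is $O(\rho^{-3\beta})$ and has integral at most one, so its $L^2$ norm is $O(2^{3\beta m})$. By Cauchy--Schwarz,
\[
\Bigl|\frac1{|S|}\sum_{y\in S_{L-m}}\tilde F(y)\Bigr|\lesssim e_{L-m}(1-\beta,\rho)+2^{-m}+2^{-3\beta m}.
\]
Take expectations and apply \eqref{attain}.
\end{proof}

\section{Proof of Theorem~\ref{hecke}}\label{proof}

Take $\delta=\kappa/10$ in Proposition~\ref{walk}. Fix a power of two
\[
K\ge\max(8Q,\,K_0,\,3/\eta,\,28/\delta),
\]
and put $m=2K^2$. An \textbf{interval of level $j$} is one of the intervals $[l\ell_j,(l+1)\ell_j]\subset[0,T]$, with $l$ an integer. Intervals that share only an endpoint count as disjoint. For a disjoint family $\cW$ of intervals, $|\cW|$ denotes its total length.

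\subsection{Coding Orbits}
Let $\Omega=\{a_tv_\xi:|t|,|\xi|\le1\}$, so that $a^{-t}\Omega a^t\subset\Omega$ for $t\ge0$. By compactness there is a finite set $Z\subset X$ such that every $y\in X$ can be written as
\[
y=zu_{s(w)}b,\qquad z\in Z,\quad w\in\{0,1\}^{\mathbb N},\quad b\in\Omega .
\]
Choose one such representation measurably, and call $(z,w)$ the \textbf{code} of $y$. For an interval $I=[t,t+n]$ with integer endpoints, let $\cP_I$ be the partition of $X$ by the value of $(z,w|n)$, where $(z,w)$ is the code of $ya^t$. It has at most $|Z|2^n$ cells.

Suppose that $y=zu_{s(w)}b$ and $y'=zu_{s(w')}b'$, with $w|n=w'|n$. Conjugating $b^{-1}u_{s(w')-s(w)}b'$ by $a^t$, we find $t_0\in[-2,2]$ such that
\begin{equation}\label{shadow}
y'a^t=ya^tg(t),\qquad d(g(t),a_{t_0})\lesssim2^{-t}+2^{t-n}\qquad(0\le t\le n).
\end{equation}

\begin{Lemma}\label{cells}
Let $I=[t-\ell,t]\subset[0,T]$ have integer endpoints.
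\begin{enumerate}
\item If $I\subset J$, then each cell of $\cP_I$ meets $O(2^{|J|-\ell})$ cells of $\cP_J$.
\item Let $W$ be a union of at most $2^{\ell-D}$ cells of $\cP_I$. There is a function $F:X\to[0,1]$ with $\int F\,d\vol\lesssim2^{-D}$ and $\|F\|_{\Lip}\lesssim2^{2\ell}$, such that $F(xg_{w|t})=1$ whenever $x\in X$, $b\in\Omega$ and $xu_{s(w)}b\in W$.
\item Let $\int f\,d\vol=0$, $\|f\|_{\Lip}\le1$ and $\ell^{-1/4}\le\epsilon\le1$, with $\ell$ large. The set of $y$ with $|\int_If(ya^{t'})\,dt'|\ge\epsilon\ell$ meets $O(2^{\ell-c\epsilon^3\ell})$ cells of $\cP_I$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For each cell of $\cP_I$ there is a point $z_2$ such that every $y$ in the cell satisfies
\begin{equation}\label{cell}
ya^{t-\ell}\in z_2u_\xi\Omega\quad\text{for some }|\xi|\le2^{-\ell}.
\end{equation}

(1) We may assume that $J$ starts at $0$. Fix $z$ and the first $t-\ell$ digits of the code of $y$. Then $ya^{t-\ell}\in z_1u_s\Omega$, where $z_1$ is fixed and $s$ is the value of $s(\cdot)$ on the remaining digits. Lift $z_1$ and $z_2$ to a fixed compact subset of $G$, and compare with \eqref{cell}. We obtain $u_sP=gu_\xi P$, where $P$ is the upper triangular group and $g$ is one of $O(1)$ bounded elements. This is an equation on the projective line $G/P$, and it confines $s$ to $O(1)$ intervals of length $O(2^{-\ell})$. So there are $O(1)$ choices for the digits in $I$.

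(2) Let $Y=Wa^{t-\ell}\Omega^{-1}\{u_\xi:|\xi|\le2^{-\ell}\}$. By \eqref{cell}, $Y$ lies within $O(2^{-\ell})$ of a union of at most $2^{\ell-D}$ compact pieces of surface $z_2\Omega\Omega^{-1}$. Hence $F(x)=\max(0,1-2^\ell d(xa^{-\ell},Y))$ satisfies both bounds. If $y=xu_{s(w)}b\in W$, then $ya^{t-\ell}\in xg_{w|t}a^{-\ell}u_\xi\Omega$ with $|\xi|\le2^{-\ell}$. So $xg_{w|t}a^{-\ell}\in Y$.

(3) We may take $I=[0,\ell]$. By \eqref{shadow}, the integral is determined up to $O(1)$ by $(z,w|\ell)$. It is therefore enough to bound a probability, with $y=zu_{s(w)}$ and independent uniform digits. Cut $I$ into blocks of length $n=\lceil C/\epsilon\rceil$ and a remainder. The integral over the $l$-th block is within $O(1)$ of a function of $w|ln$. By \eqref{horo}, its mean given $w|(l-1)n$ is $O(1)$. So the whole integral is a martingale with at most $\ell/n$ increments of size $O(n)$, plus an error $O(\ell/n+n)\le\epsilon\ell/2$. Azuma's inequality bounds the probability by $2\exp(-c\epsilon^2\ell/n)$.
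\end{proof}

\subsection{Points with Many Atypical Neighbours}
The next estimate is the core of the argument. Its hypothesis saves only $D$ digits on each of the given intervals, while its conclusion saves nearly their entire length.

\begin{Proposition}\label{cover}
Let $J$ be an interval of level $j'$. Let $i<j_1<\dots<j_m\le j'$ be levels, with consecutive $j_l$ differing by at least $2$. Let $\cW$ be a nonempty family of level $i$ intervals in $J$, and let $T^{1/3}\le D\le\ell_i$. For each $I\in\cW$, let $W_I$ be a union of at most $2^{\ell_i-D}$ cells of $\cP_I$. Put $E=\bigcap_{I\in\cW}W_I$ and
\[
E^*=\bigl\{y:\#(E\cap\cB_{2N_j}(y))\ge2^{2\kappa\ell_j}\text{ for }j=j_1,\dots,j_m\bigr\}.
\]
Then the number of cells of $\cP_J$ that meet $E^*$ is at most
\[
2^{\,|J|-(1-3\delta)|\cW|+6\ell_{j_m}^2/D}.
\]
\end{Proposition}

\begin{proof}
Translating by the flow, we may assume that $J$ starts at $0$.

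\emph{Step 1: surviving neighbours.} Fix $j\in\{j_1,\dots,j_m\}$, and put $k=\ell_{j-1}$. Call a level $j$ interval \emph{occupied} if it contains a member of $\cW$. Ignore the first level $j$ interval of $J$, and divide the other occupied intervals into two classes by the parity of their position.

Fix one class, and choose a member of $\cW$ in each of its intervals. Let $t_1<t_2<\cdots$ be the right endpoints of the chosen intervals. Let $F_1,F_2,\dots$ be the functions that Lemma~\ref{cells}(2) attaches to the corresponding sets $W_I$. Put $t_0=0$ and $t_l'=k\lfloor t_l/k\rfloor-\ell_j$. Then $t_{l-1}\le t_l'$, and $[t_l',t_l]$ lies in the union of the $l$-th interval of the class and its left neighbour.

For $z\in Z$ and a word $w$, define
\[
S_0=\cB_{2N_j}(z),\qquad S_l=\{x\in S_{l-1}:F_l(xg_{w|t_l})=1\}.
\]
The set $S_l$ depends only on $z$ and $w|t_l$. Say that step $l$ is \emph{slow} if $|S_l|\ge2^{-D/2}|S_{l-1}|$.

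If $y=zu_{s(w)}b$, then $\cB_{2N_j}(y)=S_0u_{s(w)}b$, and every $x\in S_0$ with $xu_{s(w)}b\in E$ belongs to all the $S_l$. So for the code of a point of $E^*$ we have
\[
2^{2\kappa\ell_j}\le|S_l|\le|S_0|\le2^{\ell_j}\qquad\text{for all }l .
\]
For such a code, all but at most $2\ell_j/D$ steps are slow.

\emph{Step 2: a slow step restricts a block of digits.} Fix $z$ and $w|t_l'$. These determine $S_{l-1}$; assume that $|S_{l-1}|\ge2^{2\kappa\ell_j}$. The next $L=t_l-t_l'$ digits form $K$ blocks of length $k$, followed by a tail shorter than $k$.

The set $S=S_{l-1}g_{w|t_l'}$ lies in a Hecke ball of radius $2N_j$. By Lemma~\ref{dioph}(1) and \eqref{sizes}, it is $2^{-L/10}$-separated. Also $|S|\ge2^{\delta L}$, since $L\le2\ell_j$. If the next $L$ digits are drawn from any $(\delta,k)$-diffuse law, then Proposition~\ref{walk} gives
\begin{equation}\label{notslow}
\E\,\frac{|S_l|}{|S_{l-1}|}\le C2^{-D}+C2^{2\ell_i-\eta\ell_j}<2^{-D/2}.
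\end{equation}
Here we used $\eta\ell_j\ge3\ell_i$ and $T^{1/3}\le D\le\ell_i$.

Call a word of $K$ blocks \emph{rich} if some tail completes it to a slow step. Recursively, call a word of fewer blocks rich if it has at least $2^{\delta k}$ rich extensions by one block. We claim that the empty word is not rich. Otherwise, choose each block uniformly among the rich extensions, and then append a suitable tail. Any $n$ consecutive digits contain at least $n/k-2$ whole blocks, so this random word is $(\delta,k)$-diffuse. It always produces a slow step, which contradicts \eqref{notslow}.

It follows that in a slow step, some block turns a word that is not rich into a rich one. Given the preceding digits, that block belongs to a list of fewer than $2^{\delta k}$ words.

Each block is an interval of level $j-1$, and it is used by at most one step of each class. Merge the lists from the two classes, taking a list to be empty where we have not defined one. We have then attached to each level $j-1$ interval $I'$ a list of at most $2^{2\delta|I'|}$ words, depending only on $z$ and the digits before $I'$. Call $I'$ a \emph{hole} of $(z,w)$ if the digits of $w$ in $I'$ are on this list.

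Consider the code of a point of $E^*$. By Step 1, all but at most $1+4\ell_j/D$ occupied intervals have a hole of level $j-1$ inside them or inside their left neighbour. The exceptional intervals have total length at most $\Lambda=5\ell_{j_m}^2/D$.

\emph{Step 3: choosing disjoint holes.} Fix the code of a point of $E^*$. We build a disjoint family $\mathcal U$ of holes by running through $j=j_m,\dots,j_1$ in decreasing order.

When we reach $j$, all holes chosen so far have level at least $j+1$. So the level $j$ intervals that lie in one of them, or whose left neighbour does, have total length at most $(1+1/K)|\mathcal U|$. Discard these and the exceptional intervals. For each remaining occupied interval, add one of its holes to $\mathcal U$. The new holes are disjoint from the old ones, and each is chosen at most twice. Hence each of the $m$ rounds adds length at least
\[
\frac1{2K}\Bigl(|\cW|-\Lambda-\bigl(1+\tfrac1K\bigr)|\mathcal U|\Bigr),
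\]
where $\mathcal U$ now denotes the final family. Since $m=2K^2$, summing gives $(1+2/K)|\mathcal U|\ge|\cW|-\Lambda$. As $2/K\le\delta$, we obtain
\[
(1-2\delta)|\mathcal U|\ge(1-3\delta)|\cW|-\Lambda .
\]

\emph{Step 4: counting.} Holes have level at least $i$. So there are at most $|Z|3^{T^{1/3}}\le2^{\ell_{j_m}^2/D}$ possible pairs $(z,\mathcal U)$. Given such a pair, choose the digits from left to right, using the list inside each hole. This gives at most $2^{|J|-(1-2\delta)|\mathcal U|}$ words, and the proposition follows.
\end{proof}

\subsection{Nearly Maximal Entropy}
Let $\cP_I(y)$ be the cell containing $y$. Define the \textbf{entropy deficit} of $y$ on $I$ by
\[
D(y,I)=\max\bigl(0,\lfloor|I|+\log_2\mu(\cP_I(y))\rfloor\bigr)\in[0,|I|].
\]
Two facts are immediate from the definition.
\begin{enumerate}
\item[(D1)] For $D>0$, the set $\{y:D(y,I)\ge D\}$ is a union of at most $2^{|I|-D}$ cells of $\cP_I$.
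\item[(D2)] If a set $E$ meets at most $2^{|I|-D}$ cells of $\cP_I$, then for all $\Lambda>0$ we have $\mu\{y\in E:D(y,I)<D-\Lambda\}\le2^{1-\Lambda}$.
\end{enumerate}

\begin{Lemma}\label{typical}
Outside a set of $\mu$-measure $O(2^{-h})$, every point $y$ has the following properties, for all intervals $I,J$ of any levels.
\begin{enumerate}
\item[(a)] At most $h/10$ levels are bad for $y$.
\item[(b)] If $I\subset J$ and $D(y,I)\ge T^{1/3}$, then $D(y,J)\ge\frac12D(y,I)$.
\item[(c)] If the level of $J$ is good, then $D(y,J)\le(1-\kappa)|J|$.
\item[(d)] Suppose that $(i,j^*]$ contains $2m$ good levels and that $J$ has level at least $j^*$. Let $D\ge T^{1/3}$, and let $\cW$ be a family of level $i$ intervals $I\subset J$ with $D(y,I)\ge D$. Then
\[
D(y,J)\ge(1-3\delta)|\cW|-7\ell_{j^*}^2/D .
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (a) is Lemma~\ref{riesz}. We show that each other part fails on a set of measure smaller than any power of $1/T$.

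For (b), fix $I$, $J$ and an integer $D\ge T^{1/3}$. By (D1) and Lemma~\ref{cells}(1), the set where $D(y,I)=D$ meets $O(2^{|J|-D})$ cells of $\cP_J$. By (D2), the part of it where $D(y,J)<D/2$ has measure $O(2^{-D/2})$.

For (c), let $J$ have level $j$. The set where the inequality fails is a union of at most $2^{\kappa\ell_j}$ cells. Apply \eqref{shadow} at the midpoint of $J$, and then Lemma~\ref{dioph}(2) with $N=4N_j$, which \eqref{sizes} permits. This shows that each cell has $O(\ell_j^2)$ points in any Hecke ball of radius $2N_j$. So the set is $j$-sparse, and Lemma~\ref{sparse} applies.

For (d), we may assume that $D$ is an integer and that $\cW$ is nonempty. Among the $2m$ good levels choose $j_1<\dots<j_m$ with gaps at least $2$. There are at most $T^{O(1)}2^{T^{1/3}}$ possibilities for $(J,i,\cW,D,j_1,\dots,j_m)$. Fix one of them, and apply Proposition~\ref{cover} with $W_I=\{y:D(y,I)\ge D\}$.

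The set $E\setminus E^*$ is the union of $m$ sets, the $l$-th of which is $j_l$-sparse. By Lemma~\ref{sparse}, its points for which all the $j_l$ are good have measure at most $4m2^{-2\kappa T^{2/3}}$. By the proposition and (D2) with $\Lambda=\ell_{j_m}^2/D$, the inequality in (d) fails on a subset of $E^*$ of measure at most $2^{1-T^{2/3}}$. These bounds remain negligible after summing over all possibilities.
\end{proof}

Let $\Psi_j(y)$ be the mean of $\gamma(I)=(D(y,I)/|I|)^{1/2}$ over all intervals $I$ of level $j$.

\begin{Proposition}\label{entropy}
There is $c_1>0$ such that $\Psi_{2h}(y)\lesssim T^{-c_1/5}$ for every $y$ with properties \textup{(a)--(d)}.
\end{Proposition}

\begin{proof}
Put $q=\sqrt{1-\kappa}/(1-4\delta)$. Since $\delta=\kappa/10$, we have $\frac12\le q<1$. Regard all integers above $3h$ as good, and define
\[
\varphi(j)=3h-j-4\,\#\{\text{bad levels above }j\}.
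\]

Fix a level $i$ and a number $u\in[T^{-1/6},1]$. Let $\pi_i(u)$ be the proportion of level $i$ intervals with $\gamma(I)\ge u$. These intervals have deficit at least $D=u^2\ell_i\ge T^{1/3}$. Let $j^*=i+n^*$ be the $2m$-th good integer above $i$. Let $j'=i+n'$ be the first good integer with
\begin{equation}\label{jump}
n'\ge4n^*+6\log_K(1/u)+2 .
\end{equation}
Each bad level in $(i,j']$ delays $j'$ by at most $4$, so
\begin{equation}\label{cost}
\varphi(i)-\varphi(j')\le8m+3+6\log_K(1/u).
\end{equation}

We claim that
\begin{equation}\label{contract}
\pi_i(u)\le q\,\Psi_{j'}\qquad\text{if }j'\le3h .
\end{equation}
Let $J$ have level $j'$, and let $\pi$ be the proportion of its level $i$ subintervals with $\gamma(I)\ge u$. It suffices to show that $\pi\le q\gamma(J)$. By (d),
\[
\gamma(J)^2\ge(1-3\delta)\pi-\varepsilon,\qquad\varepsilon=7u^{-2}K^{2n^*-n'}.
\]
If $\pi\ge\varepsilon/\delta$, then (c) gives $(1-4\delta)\pi\le\gamma(J)^2\le\sqrt{1-\kappa}\,\gamma(J)$, as required. If $0<\pi<\varepsilon/\delta$, then (b) gives $\gamma(J)\ge\frac12uK^{-n'/2}$. By \eqref{jump},
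\[
\frac\pi{\gamma(J)}\le\frac{14}\delta\,u^{-3}K^{2n^*-n'/2}\le\frac{14}{\delta K}\le q .
\]
This proves \eqref{contract}.

Choose $c_1\in(0,\frac16)$ so small that $q'=qK^{c_1(8m+3)}/(1-6c_1)<1$, and put $A=1/(1-q')\ge2$. We show by downward induction on $i$ that $\Psi_i\le AK^{-c_1\varphi(i)}$.

For $u\ge T^{-1/6}$ we have $\pi_i(u)\le qAK^{-c_1\varphi(j')}$. When $j'\le3h$, this follows from \eqref{contract} and the inductive hypothesis. When $j'>3h$, it holds because $\varphi(j')<0$ and $qA\ge1$. Using \eqref{cost},
\[
\Psi_i=\int_0^1\pi_i(u)\,du\le T^{-1/6}+qAK^{-c_1\varphi(i)}K^{c_1(8m+3)}\int_0^1u^{-6c_1}\,du .
\]
Since $\varphi(i)\le h$, we have $T^{-1/6}=K^{-h/2}\le K^{-c_1\varphi(i)}$. The right side is thus at most $(1+q'A)K^{-c_1\varphi(i)}=AK^{-c_1\varphi(i)}$, which completes the induction.

Finally, (a) gives $\varphi(2h)\ge3h/5$, so $\Psi_{2h}\le AT^{-c_1/5}$.
\end{proof}

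\begin{proof}[Proof of Theorem~\ref{hecke}]
Let $\int f\,d\vol=0$ and $\|f\|_{\Lip}\le1$. Assume first that \eqref{window} holds, and put $\epsilon=T^{-c_1/20}$. Apply Lemma~\ref{cells}(3) and (D2) to the intervals of level $2h$. Outside a set of $y$ of measure $O(1/T)$, every such interval $I$ with $|\int_If(ya^t)\,dt|\ge\epsilon|I|$ has $\gamma(I)\gtrsim\epsilon^{3/2}$. If $y$ also has properties (a)--(d), then Proposition~\ref{entropy} gives
\[
|A_{T\log2}f(y)|\le\epsilon+O\bigl(\epsilon^{-3/2}\Psi_{2h}(y)\bigr)\lesssim\epsilon .
\]
Since $2^{-h}$ is a fixed negative power of $T$, we conclude that
\begin{equation}\label{final}
\int_X|A_{T\log2}f|\,|\Phi|^2\,d\vol\lesssim T^{-c}.
\end{equation}

Now let $\Phi$, $\omega$ and $\tau$ be as in the theorem. We may assume that $\omega+1/\tau$ is small. Take the largest $T=K^{3h}$ with $T\le(\omega+1/\tau)^{-1/4}$. Projecting $\Phi$ to the window \eqref{window} and normalizing changes it by $O(\omega T^3)=O(1/T)$ in $L^2$. All translates of the new vector by the flow also satisfy \eqref{window}. Up to an error $O(T/\tau)$, the function $A_\tau f$ is an average of translates of $A_{T\log2}f$. Applying \eqref{final} to each translate proves the theorem.
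\end{proof}

\begin{thebibliography}{BHMWW}

\bibitem[BH]{BH} T. B\'enard and W. He, \emph{Multislicing and effective equidistribution for random walks on some homogeneous spaces}, arXiv:2409.03300.

\bibitem[BHZ]{BHZ} T. B\'enard, W. He and H. Zhang, \emph{Khintchine dichotomy for self-similar measures}, arXiv:2409.08061.

\bibitem[BHMWW]{BHMWW} A. Bisain, P. Humphries, A. Mandelshtam, N. Walsh and X. Wang, \emph{Subconvexity implies effective quantum unique ergodicity for Hecke--Maa\ss{} cusp forms on $\SL_2(\mathbb Z)\backslash\SL_2(\R)$}, Essential Number Theory \textbf{3} (2024), no.~1.

\bibitem[Bo]{Bo} J. Bourgain, \emph{The discretized sum-product and projection theorems}, J. Anal. Math. \textbf{112} (2010).

\bibitem[BFLM]{BFLM} J. Bourgain, A. Furman, E. Lindenstrauss and S. Mozes, \emph{Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus}, J. Amer. Math. Soc. \textbf{24} (2011).

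\bibitem[BoL]{BoL} J. Bourgain and E. Lindenstrauss, \emph{Entropy of quantum limits}, Comm. Math. Phys. \textbf{233} (2003).

\bibitem[BLMV]{BLMV} J. Bourgain, E. Lindenstrauss, P. Michel and A. Venkatesh, \emph{Some effective results for $\times a\times b$}, Ergodic Theory Dynam. Systems \textbf{29} (2009).

\bibitem[Br]{Br} S. Brooks, \emph{Logarithmic-scale quasimodes that do not equidistribute}, Int. Math. Res. Not. (2015); arXiv:1303.2484.

\bibitem[BL]{BL} S. Brooks and E. Lindenstrauss, \emph{Joint quasimodes, positive entropy, and quantum unique ergodicity}, Invent. Math. \textbf{198} (2014); arXiv:1112.5311.

\bibitem[HS]{HS} R. Holowinsky and K. Soundararajan, \emph{Mass equidistribution for Hecke eigenforms}, Ann. of Math. \textbf{172} (2010).

\bibitem[KM]{KM} D. Kleinbock and G. Margulis, \emph{Bounded orbits of nonquasiunipotent flows on homogeneous spaces}, Amer. Math. Soc. Transl. (2) \textbf{171} (1996).

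\bibitem[Lin]{Lin} E. Lindenstrauss, \emph{Invariant measures and arithmetic quantum unique ergodicity}, Ann. of Math. \textbf{163} (2006).

\bibitem[LY]{LY} J. Liu and Y. Ye, \emph{Subconvexity for Rankin--Selberg $L$-functions of Maass forms}, Geom. Funct. Anal. \textbf{12} (2002).

\bibitem[LS]{LS} W. Luo and P. Sarnak, \emph{Quantum ergodicity of eigenfunctions on $\PSL_2(\mathbb Z)\backslash\mathbb H^2$}, Publ. Math. IH\'ES \textbf{81} (1995).

\bibitem[RS]{RS} Z. Rudnick and P. Sarnak, \emph{The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. \textbf{161} (1994).

\bibitem[Sa]{Sa} P. Sarnak, \emph{Estimates for Rankin--Selberg $L$-functions and quantum unique ergodicity}, J. Funct. Anal. \textbf{184} (2001).

\bibitem[Sh]{Sh} Z. Shem-Tov, \emph{Positive entropy using Hecke operators at a single place}, arXiv:2002.08057.

\bibitem[SS]{SS} Z. Shem-Tov and L. Silberman, \emph{Arithmetic quantum unique ergodicity for products of hyperbolic $2$- and $3$-spaces}, arXiv:2206.05955.

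\bibitem[Wa]{Wa} T. Watson, \emph{Rankin triple products and quantum chaos}, arXiv:0810.0425.

\bibitem[Wo]{Wo} S. Wolpert, \emph{Semiclassical limits for the hyperbolic plane}, Duke Math. J. \textbf{108} (2001).

\bibitem[Ze]{Ze} S. Zelditch, \emph{On the rate of quantum ergodicity I: upper bounds}, Comm. Math. Phys. \textbf{160} (1994).

\end{thebibliography}

\end{document}
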